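# The velocity gradient alone controls two-dimensional water waves with angled crests

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kinsey and Wu proved an a priori estimate $dE/dt\le p(E)$ for two-dimensional gravity water waves, in a class that allows angled crests and a vanishing Taylor coefficient. We show that their energy is bounded, on any time interval, in terms of the initial data and $\int\|\nabla v\|_{L^\infty}dt$ alone. Apart from the absence of self-intersections, nothing is assumed about the surface or the pressure at positive times. Consequently a wave that is smooth, or has finitely many acute crests or cusps, can break down only by self-intersection or by divergence of $\int\|\nabla v\|_{L^\infty}dt$.

## 1. Introduction

### 1.1 The equations

The fluid is inviscid, incompressible, irrotational and infinitely deep. Gravity equals $1$ and there is no surface tension. Let $Z(\cdot,t)$ map
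$$\Pi=\{w=x-iy:\ y>0\}$$
conformally onto the fluid, and let $v$ be the velocity. The unknowns are the holomorphic functions
$$U=\bar v\circ Z,\qquad R=1/Z',$$
with $U\to0$ and $R\to1$ as $y\to\infty$. A prime denotes $\partial_x$. We treat both the whole line and the $2$-periodic setting of [KW].

Let $\mathbb P$ and $\bar{\mathbb P}$ be the projections onto strictly negative and strictly positive frequencies. On $y=0$ the equations are [Wu97, KW]
$$D_tU=i-iAR,\qquad D_tR=R\,(b'-R\overline{U'}),\qquad D_t=\partial_t+b\partial_x, \tag{1.1}$$
where
$$b=2\operatorname{Re}\mathbb P(U\bar R),\qquad A(x)=1+\frac1{2\pi}\int_{\mathbb R}\frac{|U(x)-U(\xi)|^2}{(x-\xi)^2}\,d\xi .$$
In the periodic case the mean of $\operatorname{Re}(U\bar R)$ is added to $b$. This constant plays no role.

The Taylor coefficient is $A|R|$. At a crest of interior angle $\nu\pi$ one has $|R|\approx|x-x_0|^{1-\nu}$, so the Taylor coefficient vanishes there.

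Write $\|f\|$ for the $L^2$ norm on the boundary and $\|f\|_{1/2}=\||\partial_x|^{1/2}f\|$. Put
$$D=R\,\partial_x,\qquad S=DU,\qquad L(t)=\sup_\Pi|S|=\|\nabla v(t)\|_{L^\infty}.$$
In its characterization by position and velocity, the Kinsey–Wu energy is
$$\mathcal E=\|U'\|^2+\|R'\|^2+\|S\|_{1/2}^2+\|R\|_\infty^2+\|D^2U\|^2+\|D^2R\|^2+\|RD^2U\|_{1/2}^2 .$$
It allows cusps and crests of angle less than $\pi/2$.

We call a solution *regular* if $(U,R-1)\in C_tH^4\cap C_t^1H^3$. This includes the solutions in the main theorem of [KW]. No lower bound on $|R|$ is assumed.

### 1.2 Previous results

**Waves with crests.**

* Kinsey and Wu [KW] proved $dE/dt\le p(E)$ for regular solutions. Here $p$ is a polynomial and $E$ is polynomially equivalent to $\mathcal E$.
* Wu [Wu19] proved local well-posedness in the class $\mathcal E<\infty$. She also showed that smooth solutions persist while $\mathcal E$ is bounded.
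* Agrawal [Ag23] obtained the strongest estimate and breakdown criterion in this class known to me. His estimate is scale invariant and uniform in gravity. His control quantity is built from $\|S\|_{L^\infty\cap\dot H^{1/2}}$ and $(1+\|U'\|)\|R'\|$. It therefore involves Sobolev norms of the velocity and two derivatives of the surface.

Córdoba, Enciso and Grubic [CEG] treat corners of varying angle, which lie outside this class.

**Smooth waves.** Criteria of Beale–Kato–Majda type appear in [dP, WZZZ, HIT, AIT, IPTT].

* Ifrim, Pineau, Tataru and Taylor [IPTT] allow vorticity and any dimension. They require $v\in L^1_tW^{1,\infty}$, a surface in $L^1_tC^{1,1/2}$, uniform $C^{1/2+\epsilon}$ and $C^{1,\epsilon}$ bounds on the velocity and the surface, and a lower bound on the Taylor coefficient.
* In two dimensions, [HIT] and [AIT] use BMO-type norms, in [AIT] with fewer derivatives. They also require control of the surface and two-sided bounds on $|Z'|$.

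All these criteria contain a hypothesis on the regularity of the surface up to the breakdown time.

### 1.3 New results

Let $K_x(w)=y/(\pi|w-x|^2)$ be the Poisson kernel. Define
$$J=\sup_x\iint_\Pi K_x\,|U'R'|,\qquad \Lambda=L+J .$$
We will see that $J\lesssim\|U'\|\|R'\|$, so $\Lambda$ is dominated by Agrawal's control quantity. We split the energy into two levels:
$$E_0=\int A|R'|^2+\|S\|_{1/2}^2,\qquad E_1=\int A|D^2R|^2+\|RD^2U\|_{1/2}^2 .$$
The lower-order quantities are collected in
$$N=e+E_0+\|U'\|+\|A\|_\infty+\|R\|_\infty .$$

**Theorem 1.** There is a universal constant $C$ such that every regular solution, periodic or on the line, satisfies
$$|\dot E_0|\le C\Lambda E_0, \tag{1.2}$$
$$N(t)\le N(s)\exp\Big(C\int_s^t(1+\Lambda)\Big)\qquad(s\le t), \tag{1.3}$$
$$|\dot E_1|\le CN^C(1+L)(1+E_1), \tag{1.4}$$
$$\mathcal E\le CN^C(1+E_1),\qquad N+E_1+\Lambda\le C(1+\mathcal E)^2. \tag{1.5}$$

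This contains the estimate of [KW], for the equivalent energy $N+E_1$. The key new estimate is (1.2). It closes one derivative below $\mathcal E$, and its constant does not depend on the geometry.

To eliminate $J$, fix $\gamma\in(\frac12,1]$ and set
$$\Gamma(t)=\sup_{x\ne\xi}\frac{|R(\xi,t)|}{|R(x,t)|+|x-\xi|^\gamma}.$$
We need $\Gamma$ to be finite only at $t=0$. For a suitable $\gamma$ this holds for every regular solution. It also holds if $R$ has finitely many boundary zeros, each of one of these types:

* an acute crest, where $|R|\approx|x-x_0|^{1-\nu}$ with $0<\nu<\frac12$;
* a cusp, where $|R|\approx|x-x_0|\,|\log|x-x_0||^q$.

Thus the full range of angles in [KW] is covered.

**Theorem 2.** Consider a regular solution, periodic or on the line, such that $Z(\cdot,t)$ is injective on $\Pi$ for each $t$. Then
$$\log\log\big(e+\mathcal E(t)\big)+\int_0^t\Lambda\ \le\ C_\gamma\Big(t+\log\big(e+\mathcal E(0)+\Gamma(0)\big)\Big)\exp\Big(C_\gamma\int_0^t\|\nabla v\|_{L^\infty}\Big). \tag{1.6}$$

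Injectivity only says that the fluid does not overlap itself. No chord-arc constant enters the bound.

**Theorem 3.** On the line, consider a smooth solution, or one of Wu's possibly singular solutions with $\mathcal E<\infty$. (Both classes are recalled in §7.) Suppose its maximal time of existence $T^*$ is finite.

1. Then $\int_0^{T^*}\Lambda\,dt=\infty$.
2. Suppose also that $Z(\cdot,t)$ is injective on $\Pi$ for $t<T^*$, and that $\Gamma(0)<\infty$ for some $\gamma\in(\frac12,1]$. The latter is automatic for smooth solutions. Then (1.6) holds, and
$$\int_0^{T^*}\|\nabla v(t)\|_{L^\infty}\,dt=\infty .$$

To my knowledge, part 2 is new even for smooth waves. While $\nabla v\in L^1_tL^\infty$, a smooth non-self-intersecting wave cannot develop a corner, infinite curvature, or a zero of the Taylor coefficient. Self-intersection itself does occur [CCFGG].

Finiteness of $\mathcal E$ alone gives $\Gamma<\infty$ with the endpoint exponent $\gamma=\frac12$. For borderline data admitting no larger exponent, we prove only part 1.

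The proofs of Theorems 1 and 2 use only classical analysis. Theorem 3 also uses Wu's well-posedness theory.

## 2. Conventions and tools

We write $\partial=\frac12(\partial_x+i\partial_y)$ and $\bar\partial=\frac12(\partial_x-i\partial_y)$. Single integrals are over the boundary and double integrals over $\Pi$. In the periodic case both are over one period, unless the domain is displayed. Put
$$\|f\|_\circ^2=\iint|f|^2,\qquad \|f\|_*^2=4\iint y|f|^2 .$$

Let $\mathcal Hf$ be the harmonic extension of $f$. A boundary function is called holomorphic if $\mathcal Hf$ is, and is then identified with $\mathcal Hf$. We write $f\equiv g$ if $f-g$ is holomorphic. This relation is preserved by $\partial_x$ and by holomorphic multipliers, and it implies $\bar{\mathbb P}f=\bar{\mathbb P}g$.

Let $f,g$ be holomorphic, with $g\to0$ as $y\to\infty$. Plancherel's theorem gives
$$\|f'\|_*\le\|f\|,\quad \|f\|_{1/2}^2=2\|f'\|_\circ^2,\quad \int f\bar g=-4\iint yf''\bar g,\quad \Big|\iint f\bar g\Big|\le\tfrac12\|f\|_*\|g\|. \tag{2.1}$$
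In the third formula a constant may be added to $f$ when $g$ is integrable, since then $\int g=0$.

For holomorphic $\varphi$, the identity $\varphi'f=(\varphi f)'-\varphi f'$ gives $\|\varphi'f\|_*\le2\|\varphi\|_\infty\|f\|$. Applying this to $\exp(\varphi/\|\operatorname{Re}\varphi\|_\infty)$ yields
$$\|\varphi'f\|_*\lesssim\|\operatorname{Re}\varphi\|_\infty\|f\|. \tag{2.2}$$
Both (2.1) and (2.2) hold for Hilbert-space-valued $f,g$. In the periodic case they also hold when $f,g$ are periodic up to a common factor $e^{i\eta x}$.

We use three classical inequalities. They are Hardy's inequality, the Hardy–Littlewood embedding for holomorphic $f,g$ vanishing at $y=\infty$, and Calderón's commutator estimate [Ca]:
$$\sup_x\int_{\mathbb R}\frac{|f(x)-f(\xi)|^2}{(x-\xi)^2}\,d\xi\lesssim\|f'\|^2, \tag{2.3}$$
$$\|fg\|_\circ\lesssim\|f\|\|g\|, \tag{2.4}$$
$$\|[\bar{\mathbb P},\varphi]f'\|\lesssim\|\varphi'\|_\infty\|f\|. \tag{2.5}$$

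For holomorphic $f,g$ we have the local Douglas formula (cf. [RS])
$$Q(f,g)(x):=\frac1{2\pi}\int_{\mathbb R}\frac{(f(x)-f(\xi))\overline{(g(x)-g(\xi))}}{(x-\xi)^2}\,d\xi=2\iint_\Pi K_x\,f'\overline{g'} . \tag{2.6}$$
Indeed, both sides send $(e^{-ikw},e^{-ilw})$, for $k,l\ge0$, to $\min(k,l)e^{-i(k-l)x}$. This symbol also shows that
$$\mathbb PQ(f,g)=-i\,\mathbb P(f\overline{g'}). \tag{2.7}$$
We have $A=1+Q(U,U)$. By (2.3) and Cauchy–Schwarz,
$$\|A\|_\infty\lesssim1+\|U'\|^2,\qquad J\lesssim\|U'\|\|R'\|. \tag{2.8}$$

**A density reduction.** Once $U_t$ is replaced using (1.1), Lemmas 4 and 5 below are inequalities at a fixed time. Both sides are continuous in $(U,R-1)\in H^4$, and neither lemma needs $R\ne0$. We may therefore assume in their proofs that $U$ and $R-1$ have Fourier transforms in $C_c^\infty(-\infty,0)$, or are trigonometric polynomials. The boundary terms at infinity in those proofs then vanish.

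## 3. The transport coefficients

Set $\mu=R\overline{U'}$, so that $|\mu|=|S|$. On the boundary set $M=b'-\mu-\bar\mu$. From (1.1),
$$D_tR=R(\bar\mu+M)=\bar RS+RM,\qquad [D_t,D]=-\mu D,\qquad D_tS=-\mu S-iR(AR)'. \tag{3.1}$$
Since $-i(k-l)_+=-ik+i\min(k,l)$, we have
$$\partial_x\mathbb P(U\bar R)=\bar\mu+iQ(U,R),\qquad M=-2\operatorname{Im}Q(U,R). \tag{3.2}$$
The definition of $b$ and (2.7) give
$$b\equiv R\bar U,\qquad M\equiv\bar UR'-\bar RU',\qquad A\equiv i\bar UU'. \tag{3.3}$$
Finally, the mean value property on the disc of radius $y/2$ about $w$ gives
$$y\,|U'R'|(w)\lesssim J. \tag{3.4}$$

The next lemma bounds $D_tA$ relative to $A$. The usefulness of such a relative bound was recognized in [Ag23].

**Lemma 4.** We have $\|M\|_\infty\le4J$, $\ \|b'\|_\infty\lesssim\Lambda$, and $|D_tA|\lesssim\Lambda A$ pointwise.

*Proof.* The first two bounds follow from (3.2). By (3.2) and the maximum principle, we also have $|\nabla\mathcal Hb|\lesssim\Lambda$.

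*Step 1: the velocity in conformal coordinates.* Extend $b$ to $\Pi$ by
$$\tilde b=\mathcal Hb+R\bar U-\mathcal H(R\bar U).$$
By (3.3), $\bar\partial\tilde b=\mu$. Moreover,
$$(\tilde b-\mathcal Hb)(w)=-4\iint_\Pi G(w,\zeta)\,(R'\overline{U'})(\zeta),\qquad G=\frac1{4\pi}\log\Big(1+\frac{4y\,|\operatorname{Im}\zeta|}{|w-\zeta|^2}\Big).$$
For $|\zeta-w|\ge y/2$ we have $G\le9yK_x(\zeta)$. On the remaining disc the integral of $G$ is $O(y^2)$, and (3.4) applies. Hence $|\tilde b-\mathcal Hb|\lesssim Jy$.

Fix $x_0$, and put $X=\tilde b-b(x_0)$ and $K=K_{x_0}$. We have shown that
$$|X|\lesssim\Lambda|w-x_0|,\qquad|\operatorname{Im}X|\lesssim\Lambda y. \tag{3.5}$$
Write $X\cdot\nabla=X\partial+\bar X\bar\partial=\operatorname{Re}X\,\partial_x-\operatorname{Im}X\,\partial_y$. Then
$$|X\cdot\nabla K|\le\Big(\frac{|\operatorname{Im}X|}{y}+\frac{2|X|}{|w-x_0|}\Big)K\lesssim\Lambda K. \tag{3.6}$$

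*Step 2: an identity for $D_tA$.* The pressure
$$p=y+\tfrac12\big(\mathcal H|U|^2-|U|^2\big)$$
satisfies $\Delta p=-2|U'|^2$. On the boundary, $p=0$ and $\partial_yp=A$. In $\Pi$ we have
$$U_t=i-\tilde bU'-2R\,\partial p,$$
because the right side is bounded, is annihilated by $\bar\partial$, and has the boundary values prescribed by (1.1). Hence, by (2.6),
$$D_tA(x_0)=4\operatorname{Re}\iint_\Pi K\,\overline{U'}\,\partial\big(U_t+b(x_0)U'\big)=-4\operatorname{Re}\iint_\Pi K\,\partial\big(X|U'|^2+2\mu\,\partial p\big).$$

The function $u=X\cdot\nabla p$ is bounded and vanishes on the boundary. Since $\bar\partial X=\mu$,
$$\Delta u=4\operatorname{Re}\partial\big(2\mu\,\partial p-X|U'|^2\big).$$
Therefore
$$D_tA(x_0)=-\iint_\Pi K\Delta u-8\operatorname{Re}\iint_\Pi K\,\partial(X|U'|^2)=\partial_yu(x_0)+4\iint_\Pi|U'|^2\,X\cdot\nabla K .$$
The integration by parts produces no term at $x_0$, because $X(x_0)=0$.

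Finally, $\partial_yu(x_0)=-A(x_0)\,\partial_y\operatorname{Im}X(x_0)$. Both terms are thus $O(\Lambda A(x_0))$, by (3.5), (3.6) and (2.6). ∎

Let $h$ be the flow of $b$ from time $s$ to time $t$, and let $c=C\int_s^t\Lambda$. Lemma 4 and (3.1) give
$$e^{-c}\le h'\le e^c,\qquad e^{-c}|R(x,s)|\le|R(h(x),t)|\le e^c|R(x,s)|. \tag{3.7}$$
The second bound also holds with $A$ in place of $|R|$. It follows from (3.7) that
$$\Gamma(t)\le e^{2c}\,\Gamma(s). \tag{3.8}$$

## 4. The lower energy

The constants in the next lemma are independent of the size and oscillation of $A$ and $R$. This is essential for Theorem 2. We achieve it by writing $A$ as the squared norm of a vector-valued holomorphic function.

**Lemma 5.** With universal constants,
$$\|U'R'\|_\circ+\|RU''\|_\circ+\|A^{-1/2}DA\|\lesssim E_0^{1/2}, \tag{4.1}$$
$$\Big|\int\overline{S'}\,R^2\big(A'-i|U'|^2\big)\Big|\lesssim LE_0, \tag{4.2}$$
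$$\|A^{1/2}DM\|\lesssim\Lambda E_0^{1/2}. \tag{4.3}$$

*Proof.* *Step 1: factoring $A$.* For $\eta>0$ let $W_\eta=\mathbb P(e^{i\eta x}U)$. Set
$$W=\big(1,(W_\eta)_{\eta>0}\big):\ \Pi\to\mathbb C\oplus L^2(0,\infty).$$
This function is holomorphic. On the line, under the density reduction, $W_\eta^{(j)}=O((1+|w|)^{-1-j})$, and $W_\eta=0$ for large $\eta$. The identity
$$y\int_0^{\min(k,l)}e^{-(k+l-2\eta)y}\,d\eta=\tfrac12\big(e^{-|k-l|y}-e^{-(k+l)y}\big)$$
shows that $p=y|W|^2$. In particular $A=|W|^2$ on the boundary.

The equation $\Delta p=-2|U'|^2$ becomes
$$2y|W'|^2+\partial_y|W|^2=-|U'|^2. \tag{4.4}$$
Take inner products to be linear in the first entry. Since $\partial_yW=-iW'$, equation (4.4) at $y=0$ gives
$$2\langle W,W'\rangle=A'+i|U'|^2 . \tag{4.5}$$

*Step 2: bounds on $W$.* We claim that
$$\|R'W\|+\|RW'\|+\|R''W\|_*+\|R'W'\|_*+\|RW''\|_*\lesssim E_0^{1/2}. \tag{4.6}$$
Green's identity for $p$ and $|R'|^2$ reads
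$$\|R'W\|^2=\int A|R'|^2=\|R''W\|_*^2+2\|U'R'\|_\circ^2 .$$
This bounds $\|R'W\|$, $\|R''W\|_*$ and $\|U'R'\|_\circ$. Now use (2.1) with
$$R'W'=(R'W)'-R''W,\qquad RU''=S'-R'U'.$$
This bounds $\|R'W'\|_*$ and $\|RU''\|_\circ$.

Put $a_1=\|RW'\|$ and $a_2=\|R'W'\|_*$. By (2.1), $\|RW''\|_*\le a_1+a_2$. Applying $\partial\bar\partial$ to (4.4) gives
$$2y|W''|^2+2\partial_y|W'|^2=-|U''|^2 .$$
Multiply by $2|R|^2$ and integrate by parts in $y$. With the last inequality of (2.1), we obtain
$$\begin{aligned}4a_1^2&=2\|RU''\|_\circ^2+\|RW''\|_*^2-8\operatorname{Im}\iint\langle R'W',RW'\rangle\\&\le2\|RU''\|_\circ^2+(a_1+a_2)^2+4a_1a_2 .\end{aligned}$$
Hence $a_1\lesssim a_2+\|RU''\|_\circ$, which proves (4.6). Since $|DA|\le2A^{1/2}|RW'|$, it also proves (4.1).

*Step 3: proof of (4.2).* By (4.5) and $R^2|U'|^2=\mu S$, the integral equals
$$2\int\langle R^2W,S'W'\rangle-2i\int\overline{S'}\mu S .$$
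For the second term, $\int f=2i\iint\partial f$ gives
$$\Big|\int\overline{S'}\mu S\Big|=2\Big|\iint\overline{S'}\big(\mu S'+SR'\overline{U'}\big)\Big|\lesssim LE_0 .$$
By (2.1), the first term is at most $8\iint y\,|S'|\,|W'|\,|(R^2W)''|$. Expanding the derivative,
$$|W'|\,|(R^2W)''|\lesssim\big(|RW'|+|R'W|\big)\big(|RW''|+|R'W'|+|R''W|\big).$$
By (2.2) and (4.6),
$$\|S'RW'\|_*+\|S'R'W\|_*\lesssim LE_0^{1/2}.$$
Cauchy–Schwarz and (4.6) now give (4.2).

*Step 4: proof of (4.3).* Let $m=\mathbb PM$. By (3.3), $m=\mathbb P(U\overline{R'}-R\overline{U'})$. Also $M'=2\operatorname{Re}m'$ and $\|\operatorname{Re}m\|_\infty\lesssim J$.

Let $f$ be a component of $W$, and put $V=Rf$. We show that
$$\|Vm'\|\lesssim\Lambda\big(\|R'f\|+\|Rf'\|+\|R''f\|_*\big). \tag{4.7}$$
Squaring, integrating over the components, and using (4.6) then gives (4.3).

Decompose $\bar Vm'=\phi_1+\overline{\phi_2}$, where $\phi_1,\phi_2$ have strictly negative frequencies. In the periodic case there may also be a constant term. Outside a null set of $\eta$, this happens only for $f=1$. The constant is then $-\frac12\int\overline{R'}m=O(J\|R'\|)$, which is consistent with (4.7).

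By (2.1) and (2.2),
$$\|\phi_2\|^2=\Big|\int V\,\overline{m'\phi_2}\Big|\le\|V''\|_*\|m'\phi_2\|_*\lesssim J\|V'\|\|\phi_2\|.$$

Since $V\phi_1$ has strictly negative frequencies, the projection in $m$ can be dropped when we pair with it. Using (2.1),
$$\begin{aligned}\|\phi_1\|^2&=\int\big(U\overline{R'}-R\overline{U'}\big)'\,\overline{V\phi_1}\\&=\int\big(U'\overline{R'}-R'\overline{U'}\big)\overline{V\phi_1}-4\iint y\big(U''\overline{R''}-R''\overline{U''}\big)\overline{V\phi_1}\\&\le2L\|R'f\|\|\phi_1\|+2\|R''f\|_*\|RU''\phi_1\|_* .\end{aligned}$$
Write $RU''=S'-U'R'$. By (2.2), $\|S'\phi_1\|_*\lesssim L\|\phi_1\|$. By (3.4), subharmonicity and Fubini's theorem,
$$\|U'R'\phi_1\|_*^2\lesssim J\iint|U'R'|\,\mathcal H(|\phi_1|^2)\le J^2\|\phi_1\|^2 .$$
This proves (4.7). ∎

**Proof of (1.2) and (1.3).** For holomorphic $f$ we have $\|f\|_{1/2}^2=\int i\bar ff'$. Since $b$ is real,
$$\frac d{dt}\|f\|_{1/2}^2=2\operatorname{Re}\int-i\,\overline{f'}\,D_tf. \tag{4.8}$$
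By (3.1) and $D_tR'=(D_tR)'-b'R'$,
$$\frac d{dt}\int A|R'|^2=\int(D_tA-b'A)|R'|^2+2\operatorname{Re}\int A\overline{R'}\big(\bar RS'+\overline{R'}S+R'M+DM\big),$$
$$\frac d{dt}\|S\|_{1/2}^2=-2\operatorname{Re}\int\overline{S'}\Big(ARR'+R^2\big(A'-i|U'|^2\big)\Big).$$
The terms $A\overline{R'}\bar RS'$ and $A\overline{S'}RR'$ cancel in the sum. Lemmas 4 and 5 bound all the others by $C\Lambda E_0$. This is (1.2).

Next, $D_tU'=-b'U'-i(AR)'$. By (4.1), $\|(AR)'\|\lesssim(\|A\|_\infty E_0)^{1/2}\le N$. Hence
$$\frac d{dt}\|U'\|\lesssim(1+\Lambda)N .$$
Together with (1.2), and (3.7) for $R$ and $A$, this gives (1.3). ∎

## 5. The upper energy

In this section implicit constants may depend polynomially on $N$. Put
$$\theta=D^2U=RS',\qquad\chi=R\theta,\qquad\psi=D^2R,\qquad\vartheta=R^2U''=\theta-R'S,$$
and
$$\lambda=(1+E_1)^{1/2},\qquad\ell=1+L .$$
By (2.8) and Lemmas 4 and 5,
$$\|M\|_\infty+\|DA\|+\|RU''\|_\circ\lesssim1,\qquad\Lambda+\|b'\|_\infty+\|DM\|\lesssim\ell .$$

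### 5.1 Interpolation

A holomorphic $f$ vanishing at $y=\infty$ satisfies $\|f\|_\infty^2+\|f\|_{1/2}^2\le3\int|ff'|$. In the periodic case this uses that $f^2$ has mean zero. Thus
$$\|DR\|_\infty^2+\|DR\|_{1/2}^2\le3\|R'\|\|\psi\|,\qquad L^2\le3\|U'\|\|\theta\|. \tag{5.1}$$
By (2.4),
$$\|\theta\|^2\le2\iint|\theta\theta'|=2\iint|S'|\,|\chi'-R'\theta|\lesssim\lambda+\|\theta\|.$$
Since $D\mu=R'\mu+R^2\overline{U''}$, we conclude that
$$\|DR\|_\infty+\|DR\|_{1/2}+\|\theta\|+\|\vartheta\|+\|D\mu\|+\ell^2\lesssim\lambda^{1/2}. \tag{5.2}$$
The bounds (2.8), (5.1) and (5.2) prove (1.5).

Next we have
$$R\vartheta=\chi-S\,DR,\qquad R^3U'''=(R\vartheta)'-3R'\vartheta,\qquad|D^2\bar R|\le|\psi|+2|DR||R'|.$$
With (2.4) and (5.2), these give
$$\|R\vartheta\|_{1/2}+\|R^3U'''\|_\circ+\|\vartheta^2\|_\circ+\|D^2\bar R\|\lesssim\lambda. \tag{5.3}$$

### 5.2 Three auxiliary inequalities

The first is a product estimate of the kind used in [Ag21]:
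$$\|\varphi Rf\|_{1/2}\lesssim\|\varphi\|_\infty\|Rf\|_{1/2}+\big(\|\varphi\|_\infty+\|(R\varphi)'\|\big)\|f\|. \tag{5.4}$$
To prove it, put $\delta g=g(x)-g(\xi)$, so that $2\pi\|g\|_{1/2}^2=\int\int_{\mathbb R}|\delta g|^2(x-\xi)^{-2}dx\,d\xi$. Then apply (2.3) to
$$\delta(\varphi Rf)=\varphi(x)\,\delta(Rf)+f(\xi)\big(\delta(R\varphi)-\varphi(x)\,\delta R\big).$$

The other two hold for real-valued $f$:
$$\|(R^3f')'\|\lesssim\|\bar{\mathbb P}(R^3f')'\|+\|DR\|_\infty\|Df\|, \tag{5.5}$$
$$\|R^nf\|_{1/2}^2\le2\|\bar{\mathbb P}(R^nf)\|_{1/2}^2+n\|DR\|_\infty\|R^{n-1}f\|^2. \tag{5.6}$$

For (5.5) we follow an idea of [KW]. Write $R^3f'=\varphi g$ with $\varphi=R^3/|R|$ and $g=|R|f'$. Then $|\varphi'|\le4|DR|$. Since $g$ is real,
$$|\varphi g'|\le2|\varphi\bar{\mathbb P}g'|=2\big|\bar{\mathbb P}(\varphi g')-[\bar{\mathbb P},\varphi]g'\big|,$$
and (2.5) applies.

For (5.6), put $g=R^nf$ and observe that
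$$\|g\|_{1/2}^2-2\|\bar{\mathbb P}g\|_{1/2}^2=\int i\bar gg'=n\operatorname{Re}\int i\bar RR'|R|^{2n-2}f^2 .$$

We also use that any $g$ with $\nabla g\in L^2$ satisfies
$$\|\bar{\mathbb P}g\|_{1/2}^2\le2\|\bar\partial g\|_\circ^2. \tag{5.7}$$
Indeed, $g-\mathcal Hg$ has zero trace, so $\bar\partial(g-\mathcal Hg)$ is orthogonal to the antiholomorphic function $\bar\partial\mathcal Hg$.

### 5.3 The equation for $\psi$

Direct computation and (3.1) give
$$D^2(Rf)=f\psi+(R^3f')',\qquad[D_t,D^2]=-2\mu D^2-(D\mu)D. \tag{5.8}$$
Thus
$$D_t\psi=D^2(\bar RS)+D^2(RM)-2\mu\psi-D\mu\,DR .$$
The last two terms are $O(\ell\lambda)$ in $L^2$. By (5.2) and (5.3),
$$D^2(\bar RS)=|R|^2\theta'+2\theta D\bar R+SD^2\bar R=|R|^2\theta'+O_{L^2}(\ell\lambda),$$
$$D^2(\bar U\,DR)=R\bar U\psi'+2\mu\psi+D\mu\,DR=R\bar U\psi'+O_{L^2}(\ell\lambda).$$
By (3.3), $RM\equiv\bar U\,DR-\bar RS$ and $R\bar U\equiv b$. Hence, by (2.5),
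$$\bar{\mathbb P}D^2(RM)=[\bar{\mathbb P},b]\psi'-[\bar{\mathbb P},|R|^2]\theta'+O_{L^2}(\ell\lambda)=O_{L^2}(\ell\lambda).$$
Now (5.8), and (5.5) with $f=M$, give $\|D^2(RM)\|\lesssim\ell\lambda$. Since $|R|^2\theta'=\bar R\chi'-\bar RR'\theta$, we obtain
$$D_t\psi=\bar R\chi'+r_1,\qquad\|r_1\|\lesssim\ell\lambda. \tag{5.9}$$

### 5.4 Derivatives of $A$

By (3.3), $R^3A'\equiv i(R\mu S+b\vartheta)$. Therefore
$$\bar{\mathbb P}(R^3A')'=i\bar{\mathbb P}\big(R'\mu S+S\,D\mu+\mu\theta+b'\vartheta\big)+i[\bar{\mathbb P},b]\vartheta' .$$
By (2.5), (5.2) and (5.5),
$$\|(R^3A')'\|+\|R^3A''\|\lesssim\ell\lambda^{1/2}. \tag{5.10}$$

Similarly, $R^{2k}\partial_x^kA\equiv iR^{2k}\partial_x^k(\bar UU')$. The right side is defined in $\Pi$, and its $\bar\partial$-derivative is $iR^{2k}\partial_x^k|U'|^2$. This derivative is bounded in modulus by
$$2L|RU''|\quad(k=1),\qquad 2L|R^3U'''|+2|\vartheta|^2\quad(k=2).$$
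Combining (5.6) and (5.7) with (5.2), (5.3) and (5.10), we get
$$\|R^2A'\|_{1/2}\lesssim\lambda^{1/4},\qquad\|R^4A''\|_{1/2}\lesssim\ell\lambda. \tag{5.11}$$

### 5.5 The equation for $\chi$, and the proof of (1.4)

By (1.1), (3.1) and (5.8), we have $D_t\chi=-iAR\psi+r_2$, where
$$r_2=-iR^4A''+(\bar\mu+M-2\mu)\chi-3i\,(DR)\,R^2A'-S\mu\,DR-SR^3\overline{U''}.$$
The first term is bounded in (5.11). For the other four, apply (5.4) with
$$(\varphi,f)=(\bar\mu+M-2\mu,\ \theta),\quad(DR,\ DA),\quad(S\mu,\ R'),\quad\big(\bar S(\bar R/R)^3,\ \vartheta\big).$$
The last pair gives the complex conjugate of the last term, and for it $|(R\varphi)'|\le|\theta|+5|SR'|$. By (5.2), (5.3) and (5.11),
$$\|r_2\|_{1/2}\lesssim\ell\lambda .$$

Now (4.8) and (5.9) give
$$\dot E_1=\int(D_tA+b'A)|\psi|^2+2\operatorname{Re}\int A\bar\psi\,(\bar R\chi'+r_1)-2\operatorname{Re}\int\overline{\chi'}\,(AR\psi+ir_2).$$
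The two terms containing both $\psi$ and $\chi'$ cancel. Also $|\int\overline{\chi'}r_2|\le\|\chi\|_{1/2}\|r_2\|_{1/2}$. Hence $|\dot E_1|\lesssim\ell\lambda^2$. This is (1.4), and Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

As in [BKM], we need a logarithmic inequality. It must be uniform as $|R|\to0$.

**Lemma 6.** Let $U,R-1\in H^1$ be holomorphic, with $L$ and $N_*:=N+\Gamma$ finite. If $Z$ is injective on $\Pi$, then
$$J\le C_\gamma(1+L\log N_*).$$

*Proof.* Fix $x_0$ and put $\rho=|R(x_0)|$. For $r\in2^{\mathbb Z}$ let
$$I_r=\iint_{\Pi\cap\{r\le|w-x_0|<2r\}}K_{x_0}|U'R'| .$$
We bound $I_r$ in three ways.

(i) Bieberbach's inequality on the disc of radius $y$ about $w$ gives $|R'/R|=|Z''/Z'|\le4/y$. Since $|U'R'|=|S||R'/R|$, we get
$$I_r\lesssim L .$$

(ii) Since $\|R'\|^2\le N$, we have
$$|R'(w)|\lesssim(N/y)^{1/2},\qquad|R(w)-R(x_0)|\lesssim(N|w-x_0|)^{1/2}.$$
Let $r\le c\rho^2/N_*$, with $c$ small and universal. Then $|R|\ge\rho/2$ on the half-annulus, so $I_r\lesssim L(Nr)^{1/2}/\rho$. These scales contribute $O(L)$ in total.

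(iii) By Cauchy–Schwarz and (2.6),
$$I_r^2\lesssim A(x_0)\,r^{-2}\iint_{\Pi\cap\{|w-x_0|<2r\}}y|R'|^2 .$$
Let $\kappa=r/(w-x_0-ir)$. Then $|\kappa|\le1$ on $\Pi$, and $|\kappa|\ge\frac13$ on the domain of integration. Apply the whole-line versions of (2.1) and (2.2) to
$$\kappa^3R'=(\kappa^3R)'-3\kappa'\,\kappa^2R .$$
This bounds the last integral by
$$C\int_{\mathbb R}|\kappa^2R|^2\lesssim r\,N_*^2\min(1,\rho+r^\gamma)^2 .$$
Hence
$$I_r\lesssim N_*^{3/2}\Big(\rho\,r^{-1/2}+\min\big(r^{\gamma-1/2},\,r^{-1/2}\big)\Big).$$

Now consider the two ranges
$$c\rho^2/N_*<r\le N_*^3\rho^2,\qquad N_*^{-3/(2\gamma-1)}\le r\le N_*^3 .$$
They contain $O_\gamma(\log N_*)$ dyadic scales, however small $\rho$ is. On them we use (i). For $r\le c\rho^2/N_*$ we use (ii). On all remaining scales the bounds in (iii) form geometric series, with total $O_\gamma(1)$. ∎

**Proof of Theorem 2.** By (1.3) and (3.8),
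$$\log N_*(t)\le Y(t):=\log N_*(0)+C\int_0^t(1+\Lambda).$$
Lemma 6 gives $\dot Y\le C_\gamma(1+LY)$. By Gronwall's inequality,
$$Y(t)\le\big(\log N_*(0)+C_\gamma t\big)\exp\Big(C_\gamma\int_0^tL\Big).$$
Integrating (1.4) gives
$$\log(1+E_1(t))\le\log(1+E_1(0))+Ce^{CY(t)}\,Y(t).$$
These two bounds and (1.5) imply (1.6). ∎

## 7. Proof of Theorem 3

We work on the line. A *state* is a pair $(U,R)$ of holomorphic functions on $\Pi$, with $R\neq0$ in $\Pi$, for which
$$\mathcal E+\|U\|+\|R-1\|<\infty. \tag{7.1}$$
Each norm is understood here as its supremum over horizontal lines. The quantities $E_0,E_1,N,L,J,\Gamma$ make sense for states, using boundary values where needed. All but possibly $\Gamma$ are finite.

We use the following results of Wu [Wu97, Wu19].

**(W1) Smooth solutions.** Let $s\ge4$, $U(0)\in H^{s+1/2}$ and $R(0)-1\in H^s$, and let $1/R(0)$ be bounded on $\Pi$. There is a unique solution of this regularity on a maximal interval $[0,T^*)$. If $T^*<\infty$, then $\sup_{t<T^*}\mathcal E(t)=\infty$.

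**(W2) Singular solutions.** Every state launches a solution for a time depending only on $\mathcal E$. On that interval the smooth solutions with shifted data $(U,R)(\cdot-i\varepsilon)$ exist, with (7.1) uniformly bounded. Along a subsequence they converge to the solution, locally uniformly on $\overline\Pi$ and in time. The solution is unique in Wu's class of smoothly approximable solutions.

By uniqueness, the construction in (W2) can be restarted at any time. This defines a maximal solution. The quantity (7.1) is bounded on compact subintervals of $[0,T^*)$, and $\mathcal E$ is unbounded if $T^*<\infty$.

Smooth solutions are regular, so for them Theorem 3 follows from Theorems 1 and 2 and (W1). For singular solutions we need one more step.

**Lemma 7.** The estimates (1.3), (1.5), (3.8), and the integrated form of (1.4) hold for the solutions in (W2), with larger universal constants and with $1+\Lambda$ in place of $\Lambda$.

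*Proof.* *Step 1: shifts.* Under the shift by $\varepsilon\to0$, the functions $U',R',\theta,\psi$ converge in $L^2$, and $S,\chi$ converge in $\dot H^{1/2}$. By (2.3), $A$ converges uniformly. Hence $N,E_1,\mathcal E,L,J$ converge. In particular (1.5) holds for states.

*Step 2: semicontinuity.* Suppose states with (7.1) bounded converge locally uniformly on $\overline\Pi$. Then $N,E_1,L,J,\Gamma$ are lower semicontinuous. This follows from weak convergence, (2.6) and Fatou's lemma. For the weighted terms, use
$$\int A|f|^2=\|f\|^2+2\iint|U'|^2\,\mathcal H(|f|^2).$$
Here $U'(w)$ converges, and $\mathcal H(|f|^2)(w)$ is weakly lower semicontinuous in $f$. In particular, all five quantities are lower semicontinuous in $t$.

*Step 3: comparison for a short time.* Fix $t_0<T^*$. Let $(U_\varepsilon,R_\varepsilon)$ be the smooth approximations started at $t_0$. Their energies are uniformly bounded. By §§3–5, the following bounds are then uniform in $\varepsilon$:

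* $b_\varepsilon$ is bounded in $W^{1,\infty}$;
* $D_tU_\varepsilon'$ and $D_tR_\varepsilon'$ are bounded in $L^2$;
* $D_tS_\varepsilon$ is bounded in $L^\infty$.

For the last bound, use (3.1), (5.2), (5.10) and $\|R^2A'\|_\infty^2\le2\|DA\|\,\|R(R^2A')'\|$.

It follows that $L_\varepsilon(t)\le L(t_0)+O(t-t_0)$. The flow of $b_\varepsilon$ is within $O(t-t_0)$ of the identity in $W^{1,\infty}$. So, as $(\varepsilon,t)\to(0,t_0^+)$,
$$U_\varepsilon'(t)\to U'(t_0),\qquad R_\varepsilon'(t)\to R'(t_0)\qquad\text{in }L^2 .$$
By the bilinear bound in (2.8), $J_\varepsilon(t)\to J(t_0)$.

Combine these facts with (1.3) for the approximations and with lower semicontinuity at $t_0$. We find $\delta>0$ such that, for small $\varepsilon$ and $t\in[t_0,t_0+\delta]$,
$$L_\varepsilon(t)\le L(t)+1,\qquad J_\varepsilon(t)\le J(t)+1,\qquad N_\varepsilon(t)\le2N(t).$$

*Step 4: passing to the limit.* Apply (1.3) and (1.4) to the approximations on $[t_0,t]$, and let $\varepsilon\to0$. Use Step 1 at time $t_0$, Step 2 at time $t$, and Step 3 in the exponents. For $t\in[t_0,t_0+\delta]$ we obtain
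$$N(t)\le N(t_0)\,e^{C\int_{t_0}^t(1+\Lambda)},\qquad1+E_1(t)\le(1+E_1(t_0))\,e^{C\int_{t_0}^tN^C(1+L)}.$$
By Arzelà–Ascoli, the flows converge along a subsequence. So (3.7) passes to the limit and gives
$$\Gamma(t)\le\Gamma(t_0)\,e^{C\int_{t_0}^t(1+\Lambda)} .$$

These three inequalities concatenate without loss. By lower semicontinuity, they also persist when $t$ increases to a limit below $T^*$. Hence they hold on every compact subinterval of $[0,T^*)$. ∎

If $\int_0^{T^*}\Lambda<\infty$, Lemma 7 bounds $N$, then $E_1$, and then $\mathcal E$ on $[0,T^*)$. This contradicts (W2) and proves part 1.

Lemma 6 applies to states. With Lemma 7, the proof of Theorem 2 therefore applies unchanged and gives (1.6). If $\int_0^{T^*}\|\nabla v\|_{L^\infty}dt$ were finite, $\mathcal E$ would again be bounded on $[0,T^*)$. This contradiction proves part 2. ∎
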